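\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\s{\mathcal S}
\def\cL{\mathcal L}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\cC{\mathcal C}
\def\fR{\mathfrak R}
\def\bD{\overline\Delta}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Degeneration of toric metrics minimizing the Calabi energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the limit of any sequence of invariant K\"ahler metrics minimizing the Calabi energy on a toric manifold, in any dimension and with no stability assumption. Along a subsequence the polytope splits into convex $K$-stable pieces, over which the metrics converge to extremal metrics, and a remainder over which they collapse. The pieces are canonical for a suitable sequence and for every invariant Calabi flow that exists for all time. The main tool is an interior regularity theorem for the Abreu equation which needs neither a $C^0$ estimate nor a pointwise bound on the scalar curvature.
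\end{abstract}
\maketitle

\section{Introduction}

Calabi proposed to single out a metric in a K\"ahler class by minimizing the $L^2$ norm of the scalar curvature. The minimizers are the extremal metrics. His proposal raises three questions: when the minimum is attained, what the infimum is, and what becomes of a minimizing sequence when there is no minimizer. For polarized manifolds the first two have been answered. Existence is equivalent to a uniform version of $K$-stability (\cite{CC}, \cite{BJ}, \cite{DZ}, \cite{Tru}). Donaldson's lower bound \cite{D3} for the infimum is sharp, by work of Xia \cite{X} and Hisamoto \cite{Hi}.

Much less is known about the third question. For toric manifolds, where Guillemin \cite{G} and Abreu \cite{Ab} reduced the problem to the moment polytope, Donaldson predicted an analogue of the geometrization of three-manifolds (\cite[\S7.2]{D1}, see also \cite{Sz1}). Informally it reads as follows.

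\begin{conjecture}
The polytope decomposes canonically into stable pieces, whose new faces carry zero boundary measure, and a remainder. Along a minimizing sequence, for instance the Calabi flow, the metrics converge to complete extremal metrics over the stable pieces and collapse over the remainder.
\end{conjecture}

The closest earlier results are these. (1) Sz\'ekelyhidi \cite{Sz1} found the optimal destabilizing convex function and showed that, when it is piecewise linear, it cuts the polytope into semistable pieces. This function is studied further in \cite{LLS} and \cite{LSY}. (2) The predicted degeneration has been verified in examples governed by an ODE, by Sz\'ekelyhidi \cite{Sz2} and Tian--Zhang \cite{TZ}. (3) The candidate pieces, and complete extremal metrics on them, are studied in \cite{Se} and \cite{AAS}. (4) X.~Chen \cite{Ch} described the limits of metrics of bounded Calabi energy on Riemann surfaces. (5) Interior estimates for the Abreu equation in all dimensions were proved by Chen--Li--Sheng \cite{CLS1} assuming a $C^0$ estimate, and by Chen--Han--Li--Sheng \cite{CHLS} assuming uniform stability. These do not apply to the conjecture, where the potentials diverge and the scalar curvature is controlled only in $L^2$.

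In this paper we prove the decomposition, the convergence and the collapsing in all dimensions. We do not prove geodesic completeness; see Remark \ref{rem}.

Let $\mu:M\to\bD$ be the moment map of a compact toric manifold of complex dimension $n$, where $\Delta$ is open, and let $d\sigma$ be the usual measure on $\partial\Delta$. An invariant metric is given by a symplectic potential $u$, and its scalar curvature is $\s(u)=-\sum\partial_i\partial_ju^{ij}$. A sequence $u_k$ is \emph{minimizing} if $\int_\Delta\s(u_k)^2$ tends to the infimum over invariant metrics. For an open convex set $Q\subset\Delta$ and a function $A$ put
$$
\cL_{Q,A}(g)=\int_{\overline Q\cap\partial\Delta}g\,d\sigma-\int_QAg\,d\xi,\qquad \cL_A=\cL_{\Delta,A}.
$$
Let $B$ be Sz\'ekelyhidi's concave function on $\bD$, recalled in Lemma \ref{lem_B}.

\begin{theorem}\label{thm1}
Let $u_k$ be any minimizing sequence. After passing to a subsequence, there is an at most countable, possibly empty, family of disjoint open convex sets $Q_\alpha\subset\Delta$ with the following properties.
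\begin{enumerate}
\item On each $Q=Q_\alpha$ the function $B$ is affine. Modulo affine functions, $u_k$ converges locally uniformly on $Q$ to a smooth function $u$ with $D^2u>0$, $\nabla u(Q)=\R^n$ and $\s(u)=B$. Moreover $u_k^{ij}\to u^{ij}$ in $L^q(Q)$ for every $q<2$. Thus $u$ defines an extremal metric of finite volume on $(\C^*)^n$.
\item The limit satisfies the boundary condition
\begin{equation}\label{bc}
\int_Qu^{ij}g_{ij}\,d\xi=\cL_{Q,B}(g)\qquad\text{for all }g\in C^\infty(\R^n).
\end{equation}
The set $Q$, with zero measure on $\partial Q\cap\Delta$, is $K$-stable: $\cL_{Q,B}(g)\geq0$ for continuous convex $g$ on $\overline Q$, with equality exactly when $g$ is affine.
\item Over $\Delta\setminus\bigcup Q_\alpha$ the torus orbits collapse: $\det(u_k^{ij})\to0$ in measure.
\end{enumerate}
\end{theorem}

The pieces are located by a local form of stability. Let $\cC$ be the cone of continuous convex functions on $\bD$. The \emph{stable set} $\Delta^s$ is the union of the open balls $D\subset\Delta$ for which there is a constant $C$ with
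$$
\inf_{l\text{ affine}}\ \sup_D|g-l|\leq C\,\cL_B(g)\qquad\text{for all }g\in\cC.
$$
It depends only on the polytope. Let $\widehat Q$ denote the interior of $\overline Q$ relative to $\bD$, so that $M_Q=\mu^{-1}(\widehat Q)$ is open in $M$.

\begin{theorem}\label{thm2}
The connected components of $\Delta^s$ are convex, and the following hold.
\begin{enumerate}
\item The sets $Q_\alpha$ always lie in $\Delta^s$, so every minimizing sequence collapses over $\Delta\setminus\Delta^s$. If $\cL_B(u_k)$ is bounded, the $Q_\alpha$ are exactly the components of $\Delta^s$.
\item There is a minimizing sequence with $\cL_B(u_k)$ bounded which, for every component $Q$ of $\Delta^s$, converges in $C^\infty_{loc}(M_Q)$ to a smooth extremal metric on $M_Q$. This metric has finite volume and square integrable curvature, and it is parabolic.
\item If $u(t)$ is an invariant Calabi flow defined for all $t\geq0$, then for any $t_k\to\infty$ the sequence $u(t_k)$ is minimizing and $\cL_B(u(t_k))$ is bounded.
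\item Suppose that a component $Q$ is uniformly stable, that is, $\cL_{Q,B}(g)\geq c\int_Qg$ for some $c>0$ and all continuous convex $g\geq0$ on $\overline Q$ vanishing at a fixed point of $Q$. Then all minimizing sequences with $\cL_B(u_k)$ bounded converge on $Q$ to the same metric, without passing to subsequences.
\end{enumerate}
\end{theorem}

For example, suppose that a piecewise linear $g\in\cC$ with $\cL_B(g)=0$ cuts $\Delta$ into uniformly stable polytopes $Q$, with $\cL_{Q,B}$ vanishing on affine functions. These are then the components of $\Delta^s$, and $M$ breaks up along the creases of $g$. The collapsing part can also have interior points. This happens for the surface in \cite[\S4]{TZ}, where $\cL_B$ vanishes on a smooth non-affine convex function. The decomposition of $\Delta^s$ resembles the irreducible convex paving in martingale transport \cite{DT}.

\begin{remark}\label{rem}
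The theorems fall short of the conjecture in the following respects. Condition \eqref{bc} says in weak form that the cone angle along the new faces is zero, and parabolicity gives stochastic completeness, but geodesic completeness is left open. We do not claim that the pieces are polytopes or finite in number, and we prove uniqueness of the limit only as in (4). If $\cL_B(u_k)$ is unbounded, we do not exclude further degeneration inside $\Delta^s$.
\end{remark}

The proof rests on two observations, made in Section \ref{s3}. The determinant estimates of \cite{D2} and \cite{CLS1} survive errors that are small in $L^1$, and they need the potential to be bounded above only on one small ball. Also, the Calabi energy bounds the square root of the volume density in $W^{1,2}(\R^n)$. Section \ref{s4} derives the decomposition and the interior regularity, and Section \ref{s5} treats the toric divisors.

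\section{Toric manifolds and the Abreu equation}\label{s2}

We refer to \cite{G}, \cite{Ab} and \cite{D1} for the facts recalled here. Write $\Delta=\{\ell_j>0\text{ for all }j\}$. At each vertex exactly $n$ of the affine functions $\ell_j$ vanish, and their gradients form a basis of $\mathbb Z^n$. We may assume $0\in\Delta$. On the facet $\{\ell_j=0\}$, $d\sigma$ is the Euclidean area divided by $|\nabla\ell_j|$. Let $v=\sum\ell_j\log\ell_j$. The set $\fR(\Delta)$ of symplectic potentials consists of those $u\in v+C^\infty(\bD)$ which have positive definite Hessian on $\Delta$ and on the interior of every face.

For $u\in\fR(\Delta)$ the matrix $H=(u^{ij})$ is smooth on $\bD$, and $\det H/\prod\ell_j$ is smooth and positive. The volume of a torus orbit is a constant times $\sqrt{\det H}$. Integrating by parts over $\{\ell_j>\eps\text{ for all }j\}$ and letting $\eps\to0$ gives
\begin{equation}\label{ibp}
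\int_\Delta u^{ij}g_{ij}\,d\xi=\cL_{\s(u)}(g)
\end{equation}
for every $g\in C(\bD)\cap C^\infty(\Delta)$ whose gradient grows at most logarithmically at $\partial\Delta$. Hence
\begin{equation}\label{Lu}
\cL_{\s(u)}(u)=n|\Delta|,\qquad \cL_{\s(u)}\geq0\ \text{ on }\cC .
\end{equation}

Put $x=\nabla u(\xi)\in\R^n$ and $f(x)=\xi\cdot x-u(\xi)$, so that $D^2f=H$. We regard functions as functions of $\xi$ or of $x$, as convenient. Set
$$
\rho=\det D^2f,\qquad V=\log\rho,\qquad Z=\nabla_xV=H\nabla_\xi V=\operatorname{div}_\xi H .
$$
Then $d\xi=\rho\,dx$. \emph{Integrals and volumes $|\cdot|$ are taken with respect to $d\xi$ unless another measure is written.} The Dirichlet form and the Laplacian of the metric are
$$
\langle a,b\rangle=u^{ij}a_{\xi_i}b_{\xi_j}=f^{ij}a_{x_i}b_{x_j},\quad \E(a)=\int\langle a,a\rangle,\quad
\Box a=\operatorname{div}_\xi(H\nabla_\xi a)=f^{ij}a_{x_ix_j}.
$$
In this notation
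\begin{equation}\label{abreu}
\Box V=-\s(u),\qquad \Box f=n .
\end{equation}
Up to bounded terms, $V=\sum\log\ell_j$ and $\xi\cdot x=\sum\ell_j(0)|\log\ell_j|$. So there is $C_0$, depending only on $\Delta$, with
\begin{equation}\label{asym}
V\geq-C_0|x|-C_u,\qquad V\to-\infty\ \text{ as }|x|\to\infty .
\end{equation}

Call $g\in\cC$ normalized if $g\geq g(0)=0$. We use the following known theorem.

\begin{theorem}\label{known}
Let $A\in C^\infty(\bD)$. The equation $\s(u)=A$ has a solution in $\fR(\Delta)$ if and only if $\cL_A$ vanishes on affine functions and $\cL_A(g)\geq\lambda\int_{\partial\Delta}g\,d\sigma$ for some $\lambda>0$ and all normalized $g$.
\end{theorem}

Necessity is proved in \cite{CLS2}. Sufficiency follows from the estimates of Chen--Cheng \cite{CC} by the continuity method; see \cite{LLS}. (Along the segment from $\s(v)$ to $A$, \eqref{Lu} and Donaldson's lower bound for $\det D^2u$ bound the entropy of the normalized solutions.)

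The function $B$ below is due to Sz\'ekelyhidi \cite{Sz1}, and it was shown to be bounded in \cite{LLS}.

\begin{lemma}\label{lem_B}
There is a Lipschitz concave function $B$ on $\bD$ such that $\cL_B\geq0$ on $\cC$ and $\cL_B(\Phi)=0$, where $\Phi=-B$. For $u\in\fR(\Delta)$ and $S=\s(u)$,
\begin{equation}\label{pyth}
\int(S-B)B=\cL_S(\Phi)\geq0,\qquad \|S\|_2^2-\|B\|_2^2=\|S-B\|_2^2+2\cL_S(\Phi).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi$ minimize $\int_{\partial\Delta}g\,d\sigma+\frac12\int g^2$ among convex functions on $\Delta$, the boundary values being radial limits. A minimizer exists by Fatou's lemma, since convex functions satisfy $\inf g\geq-C\|g\|_2$ and $L^2$ bounded sets of them are locally uniformly precompact. The variations $\Phi+tg$ and $(1+t)\Phi$ give the two properties of $\cL_B$.

Let $\Phi_R$ be the supremum of the affine functions $l\leq\Phi$ with $l(0)\geq-R$. It is Lipschitz, and $\Phi_R\geq-C$ uniformly for large $R$. Given $\delta>0$, the function $h=\Phi-\Phi_R\geq0$ vanishes on $(1-\delta)\Delta$ when $R$ is large. If $0<t<1$ and $h(t\xi)>0$, a supporting function $l_0$ of $\Phi$ at $t\xi$ has $l_0(0)<-R$. So $(l_0-l)(t\xi)\leq t(\Phi-l)(\xi)$ for every $l$ as above, and therefore $h(t\xi)\leq h(\xi)$. It follows that $\int h\leq C\delta\int_{\partial\Delta}h\,d\sigma$. By minimality
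$$
0\geq\int_{\partial\Delta}h\,d\sigma+\frac12\int h(\Phi+\Phi_R)\geq(1-C\delta)\int_{\partial\Delta}h\,d\sigma .
$$
For small $\delta$ this gives $\Phi=\Phi_R$. Now \eqref{pyth} follows from $\cL_B(g)-\cL_S(g)=\int(S-B)g$ and \eqref{Lu}.
\end{proof}

\begin{lemma}\label{lem_good}
There are $u_k\in\fR(\Delta)$ with $\cL_B(u_k)\leq2n|\Delta|$ whose scalar curvatures are uniformly Lipschitz and converge to $B$ uniformly. The convergence is in $C^\infty_{loc}$ on every relatively open subset of $\bD$ where $B$ is affine. Consequently a sequence is minimizing if and only if its scalar curvature tends to $B$ in $L^2$.
\end{lemma}

\begin{proof}
Let $A_0=\s(v)$. By Theorem \ref{known}, $\cL_{A_0}(g)\geq c\int g$ for normalized $g$. Dilate $B$ slightly, mollify, and add a small affine function. This gives uniformly Lipschitz functions $B_k\in C^\infty(\bD)$ such that $|B_k-B|\leq c/2k$ and $B_k-B$ is orthogonal to affine functions. For $k\geq2$ put $A_k=(1-\frac1k)B_k+\frac1kA_0$. Then
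$$
\cL_{A_k}\geq(1-\tfrac1k)\cL_B+\tfrac1{2k}\cL_{A_0}\quad\text{on }\cC .
$$
Theorem \ref{known} provides $u_k$ with $\s(u_k)=A_k$, and \eqref{Lu} bounds $\cL_B(u_k)$. The last assertion follows from \eqref{pyth}.
\end{proof}

\section{Determinant estimates}\label{s3}

Our first estimate is an integral form of two maximum principles. The test function in (a) is Donaldson's \cite{D2}, and the one in (b) is adapted from \cite[Proposition 3.1]{CLS1}.

\begin{prop}\label{det}
Let $u\in\fR(\Delta)$, $\Lambda\geq0$ and $\mathfrak e=\int(|\s(u)|-\Lambda)_+$.

{\rm(a)} There is $T=T(\Delta,\Lambda)$ such that $|\{V>T\}|\leq2\mathfrak e$.

{\rm(b)} Suppose that $u\geq0$, and that $u\leq C_1$ on a ball $\{|\xi-\xi_0|<\delta\}\subset\Delta$. Then there is $T=T(\Delta,\Lambda,\delta,C_1)$ such that $|\{V<-T(1+|x|)\}|\leq\mathfrak e$.
\end{prop}

\begin{proof}
(a) Choose $\eps>0$ with $\eps|\xi|^2\leq\frac12$ on $\Delta$. Put $q=\eps|\xi|^2/2$ and $\psi=V+q$. Since $H\nabla V=\operatorname{div}H$,
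$$
e^{q}\operatorname{div}(e^{-q}H\nabla\psi)=-\s(u)+\eps\tr H-\eps^2H(\xi,\xi)\geq-\s(u)+\tfrac\eps2ne^{V/n}.
$$
For large $T$ the right side is at least $1-(|\s(u)|-\Lambda)_+$ on $\{\psi>T\}$. This set is relatively compact in $\Delta$ by \eqref{asym}. If $T$ is a regular value, the integral of $\operatorname{div}(e^{-q}H\nabla\psi)$ over it is nonpositive. As $0\leq q\leq\frac14$, (a) follows for regular values, and then for all large $T$ by Sard's theorem.

(b) The function $\hat f=f-\xi_0\cdot x$ satisfies $\delta|x|-C_1\leq\hat f\leq\operatorname{diam}(\Delta)|x|$. Let $\gamma=(1+|x|^2)^{1/2}$, so that $\det D^2\gamma=\gamma^{-n-2}\geq e^{-(n+2)|x|}$. Put
$$
\psi=V+b\hat f-\gamma,\qquad b=(C_0+n+4)/\delta .
$$
By \eqref{asym}, $\psi\to+\infty$ as $|x|\to\infty$. On $\{\psi<-T\}$ we have $V\leq-T+bC_1+1-(n+2)|x|$. For large $T$ this gives
$$
f^{ij}\gamma_{ij}\geq n(e^{-V}\det D^2\gamma)^{1/n}\geq\Lambda+bn+1 .
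$$
Hence $\Box\psi\leq(|\s(u)|-\Lambda)_+-1$ on this set. The integral of $\Box\psi$ over a regular sublevel set is nonnegative, so $|\{\psi<-T\}|\leq\mathfrak e$. Elsewhere $V\geq-T-b\operatorname{diam}(\Delta)|x|$.
\end{proof}

\begin{lemma}\label{fisher}
For $u\in\fR(\Delta)$ we have $\int(|H|^2+|Z|^2)\leq C(\Delta)\big(1+\int\s(u)^2\big)$. In particular the Calabi energy bounds $\sqrt\rho$ in $W^{1,2}(\R^n,dx)$.
\end{lemma}

\begin{proof}
We work on $M$. Let $h=\xi_a$ be a component of the moment map. Integration by parts gives
$$
\|\nabla h\|_4^4\leq C\|h\|_\infty\|\nabla^2h\|_2\|\nabla h\|_4^2 ,
$$
so $\|\nabla h\|_4^2\leq C\|\nabla^2h\|_2$. Since $J\nabla h$ is a Killing field, Bochner's identity gives
$$
\|\nabla^2h\|_2^2=\int_M\Ric(\nabla h,\nabla h)\,d\mathrm{vol}\leq\|\Ric\|_2\|\nabla h\|_4^2 .
$$
Thus $\|\nabla^2h\|_2$ and $\|\nabla h\|_4^2$ are at most $C\|\Ric\|_2$. In a fixed K\"ahler class, $\|\Ric\|_2^2$ differs from a multiple of the Calabi energy by a constant. Up to constant factors, $|\nabla h|^2$ is $u^{aa}$ and the Laplacian of $h$ is $Z^a$. Finally, $\int\rho\,dx=|\Delta|$ and $4\int|\nabla_x\sqrt\rho|^2dx=\int|Z|^2d\xi$.
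\end{proof}

We also need a Faber--Krahn inequality that is independent of $f$. Deriving such bounds from the Alexandrov--Bakelman--Pucci estimate goes back to \cite{BNV}.

\begin{lemma}\label{FK}
Let $f$ be smooth with $D^2f>0$, and let $\zeta\geq0$ be Lipschitz with support in $\{|x|\leq n\}$. Then $\int\zeta^2\leq C(n)\,|\{\zeta>0\}|^{1/n}\,\E(\zeta)$.
\end{lemma}

\begin{proof}
Let $w>0$ be the first Dirichlet eigenfunction of a smooth domain $D\subset\{|x|\leq n\}$, so $f^{ij}w_{ij}=-\lambda w$. The Alexandrov--Bakelman--Pucci estimate gives $\sup w\leq C\lambda(\int_Dw^n\rho\,dx)^{1/n}$. Hence $\lambda^{-1}\leq C|D|^{1/n}$. Exhaust $\{\zeta>0\}$ by smooth open sets.
\end{proof}

\section{Interior regularity}\label{s4}

Throughout this section $u_k\in\fR(\Delta)$ is any sequence such that
$$
S_k=\s(u_k)\to A\ \text{ in }L^2(\Delta),\qquad |A|\leq\Lambda .
$$
Given $a_k\in\R^n$, let $l_k$ be the affine function with gradient $a_k$ and $\min(u_k-l_k)=0$. The Legendre transforms $f_k(\cdot+a_k)-f_k(a_k)$ of $u_k-l_k$ are uniformly Lipschitz. So a subsequence converges locally uniformly to a convex function $f$ on $\R^n$. Let $u$ be the Legendre transform of $f$, and let $Q$ be the interior of $\{u<\infty\}$. By \cite[Theorems 7.17 and 11.34]{RW}, $\liminf(u_k-l_k)\geq u$ on $\bD$, and
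\begin{equation}\label{epi}
u_k-l_k\to u\ \text{ on }Q,\qquad u_k-l_k\to+\infty\ \text{ on }\bD\setminus\overline{\{u<\infty\}},
\end{equation}
both locally uniformly.

\begin{defn}
If $Q\neq\emptyset$, we call $Q$ a \emph{piece} of the subsequence and $u$ its \emph{limit potential}.
\end{defn}

If two pieces of one sequence meet, their affine functions $l_k$ differ by a bounded sequence, and the pieces coincide by \eqref{epi}. The next proof follows Lions' concentration-compactness method \cite{Li}.

\begin{prop}\label{decomp}
Some subsequence has at most countably many disjoint pieces $Q_\alpha$ such that $\det H_k\to0$ in measure on $N=\Delta\setminus\bigcup Q_\alpha$.
\end{prop}

\begin{proof}
Suppose that $m\geq0$ pieces $Q_1,\dots,Q_m$ of a subsequence have been found, with centres $a_k^\alpha$. Put $N_m=\Delta\setminus\bigcup_{\alpha\leq m}Q_\alpha$ and
$$
c_m=\limsup_k\ \sup_a|N_m\cap\{|\nabla u_k-a|\leq1\}| .
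$$
If $c_m=0$ we stop. Otherwise choose a further subsequence and points $a_k$ for which this measure is at least $c_m/2$. On $\{|\nabla u_k-a_k|\leq1\}$ the functions $u_k-l_k$ are uniformly bounded. By \eqref{epi} we obtain a piece $Q_{m+1}$ with $|Q_{m+1}\cap N_m|\geq c_m/2$, which is therefore disjoint from the earlier ones. If the process does not stop, then $c_m\to0$, and we take the diagonal subsequence.

Given $\eta>0$, fix $m$ with $c_m<\eta$. Then fix $R$ with $\sum_{\alpha\leq m}|Q_\alpha\cap\{|\nabla u_k-a_k^\alpha|>R\}|<\eta$ for large $k$. Tile $\R^n$ by cubes of diameter one. Let $\Omega_k$ be the union of the cubes at distance more than $R$ from $a_k^1,\dots,a_k^m$. For large $k$ each such cube $K$ has $\int_K\rho_k\,dx\leq2\eta$. The Gagliardo--Nirenberg inequality says
$$
\int_K\rho_k^{1+2/n}dx\leq C\Big(\int_K\rho_k\,dx\Big)^{2/n}\|\sqrt{\rho_k}\|^2_{W^{1,2}(K)} .
$$
Summing over the cubes and using Lemma \ref{fisher}, we get
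$$
\int_{\{\nabla u_k\in\Omega_k\}}(\det H_k)^{2/n}d\xi\leq C\eta^{2/n}.
$$
By \eqref{epi}, $|N\cap\{\nabla u_k\notin\Omega_k\}|\to0$. Since $\eta$ is arbitrary, the claim follows.
\end{proof}

From now on we fix a piece $Q$ and replace $u_k$ by $u_k-l_k$. Thus $u_k\geq0$, $f_k(0)=0$ and $f_k\to f$.

\begin{prop}\label{reg}
The limit $u$ is locally $C^{3,\beta}$ in $Q$ for some $\beta>0$, and $\nabla u:Q\to\R^n$ is a diffeomorphism. The function $V=-\log\det D^2u$ is bounded above and solves $\Box V=-A$ weakly. The function $u$ is smooth wherever $A$ is. Moreover $H,Z\in L^2(Q)$, and $H_k\to H$ in $L^q(Q)$ for $q<2$.
\end{prop}

The determinants of the $f_k$ need not be locally uniformly bounded, so the theorem of Caffarelli--Guti\'errez \cite{CG} is not available. We replace it by a De Giorgi--Moser argument in which the errors vanish as $k\to\infty$.

\begin{proof}
\emph{Step 1: bounds for the limit determinant.} By Lemma \ref{fisher} and the weak continuity of Monge--Amp\`ere measures, the Monge--Amp\`ere measure of $f$ is $\rho\,dx$, where $\sqrt{\rho_k}\to\sqrt\rho$ weakly in $W^{1,2}$ and strongly in $L^2_{loc}$. We may assume convergence almost everywhere. Also $\rho_k$ is bounded in $L^{1+2/n}(dx)$, and $\int\rho\,dx=|Q|>0$.

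Apply Proposition \ref{det} to $u_k$, noting that $\mathfrak e\to0$. By Fatou's lemma, for almost every $x$ either $\rho(x)=0$ or
\begin{equation}\label{twosided}
e^{-T(1+|x|)}\leq\rho(x)\leq e^T .
\end{equation}
On $\{|x|<R\}$ the $W^{1,2}$ function $\min(\sqrt\rho,e^{-T(1+R)/2})$ takes at most two values, so it is constant. Since $\rho\not\equiv0$, \eqref{twosided} holds almost everywhere.

The graph of $f$ contains no line, because $Q$ is open and nonempty. By Caffarelli's theorems \cite{Ca1}, \cite{Ca3}, $f$ is therefore strictly convex and $C^1$. So $\nabla f:\R^n\to Q$ is a homeomorphism, and $\nabla f_k$, $\nabla u_k$ converge locally uniformly. Put $V=\log\rho$.

\smallskip
\emph{Step 2: an approximate equation.} Let $x_0$ range over a fixed bounded set and let $0<r\leq1$. Subtract from $f$ and $f_k$ the tangent affine function of $f$ at $x_0$, and multiply by $5/r$. Then change $x$ affinely so that the sections $\Sigma_t=\{f<t\}$ satisfy $\{|x|<1\}\subset\Sigma_5\subset\{|x|<n\}$. This adds a constant to $V$ and multiplies the scalar curvature by $r/5$. We keep the same notation.

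Now $|A|\leq a:=\Lambda r$. By \eqref{twosided} and comparison with paraboloids, $|V|\leq C$ on $\Sigma_5$. By Alexandrov's estimate, $|\nabla f|\leq C$ on $\Sigma_4$. In Steps 2--4 the constants $C,c$ are independent of $x_0$ and $r$, while $o(1)$ refers to $k\to\infty$ with all other data fixed. Let $\varpi$ be the essential oscillation of $V$ on $\Sigma_5$. We shall prove
\begin{equation}\label{osc}
\osc_{\Sigma_{1/2}}V\leq(1-c)\varpi+Ca .
\end{equation}
We may assume $\varpi>0$. Let $W=\pm V$, $W_k=\pm V_k$, $W^*=\operatorname{ess\,sup}_{\Sigma_5}W$ and $w=W^*-W$. Choose the sign so that $w\geq\varpi/2$ on at least half of $\Sigma_2$, measured by $dx$. Put
$$
w_k=(W^*-W_k)_+,\qquad p_k=(W_k-W^*)_+ .
$$
On $\Sigma_5$ we have $p_k^2\rho_k\to0$ almost everywhere, and $p_k^2\rho_k\leq C(1+\rho_k^{1+1/n})$ is uniformly integrable. Hence $\int_{\Sigma_5}p_k^2\rho_k\,dx\to0$.

Take a smooth function $\chi(\xi)\geq0$ with compact support in $\nabla f(\Sigma_5)$, equal to $1$ near $\nabla f(\overline\Sigma_4)$. For large $k$, $\chi\circ\nabla f_k$ is supported in $\Sigma_5$ and equals $1$ on $\Sigma_4$. Computing with the metric of $u_k$, we get from \eqref{abreu} and Lemma \ref{fisher}
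$$
\int\chi\langle p_k,p_k\rangle=\pm\int p_k(\chi S_k-Z_k\cdot\nabla_\xi\chi)=o(1).
$$
Since $w_k=W^*-W_k+p_k$, every Lipschitz $\zeta\geq0$ supported in $\Sigma_4$ satisfies
\begin{equation}\label{approx}
\Big|\int\langle w_k,\zeta\rangle\Big|\leq a\int\zeta+o(1)\big(\|\zeta\|_2+\E(\zeta)^{1/2}\big).
\end{equation}

\smallskip
\emph{Step 3: $w$ is small only on a small set.} Let $\delta=\kappa\varpi$, where $\kappa\in(0,\frac14)$ will be fixed in Step 4. If $a>\delta$, then \eqref{osc} is trivial, so assume $a\leq\delta$. Put $\eta=(3-f_k)_+$. Then $\E(\eta)=n\int\eta\leq C$ by \eqref{abreu}. Taking $\zeta=\eta^2/(w_k+\delta)$ in \eqref{approx}, we find that $I=\int\eta^2\langle w_k,w_k\rangle(w_k+\delta)^{-2}$ satisfies
$$
I\leq2I^{1/2}\E(\eta)^{1/2}+C+o(1)(1+I^{1/2}).
$$
So $I\leq C$ for large $k$. Any function $h$ satisfies $|\nabla_xh|^2\leq\langle h,h\rangle\tr D^2f_k$, and $\int_{\Sigma_2}\tr D^2f_k\,dx\leq C$ by the gradient bound. Therefore
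$$
\int_{\Sigma_2}\sqrt{\rho_k}\,|\nabla_x\log(w_k+\delta)|\,dx\leq C .
$$
The integrand equals $|\nabla_x\Psi(\sqrt{\rho_k})|$ for a Lipschitz function $\Psi$ independent of $k$. So the bound passes to the limit, and $\int_{\Sigma_2}|\nabla_x\log(w+\delta)|\,dx\leq C$. The function $\big(\log\frac{\varpi}{2(w+\delta)}\big)_+$ vanishes on half of the convex set $\Sigma_2$, which contains a ball of radius $2/5$. By the Poincar\'e inequality its integral over $\Sigma_2$ is at most $C$. Thus
\begin{equation}\label{small}
\int_{\Sigma_2\cap\{w<\delta\}}\rho\,dx\leq\frac{C}{|\log4\kappa|}.
\end{equation}

\smallskip
\emph{Step 4: a lower bound for $w$.} For $t>0$ let $\zeta=(\delta(1-f_k)-w_k-t)_+$. It is supported in $\Sigma_2$ for large $k$. By \eqref{abreu} and \eqref{approx}, $\E(\zeta)\leq C\delta\int\zeta+o(1)$. Lemma \ref{FK} then gives
$$
\Big(\int\zeta\Big)^2\leq C|\{\zeta>0\}|^{1+1/n}\Big(\delta\int\zeta+o(1)\Big).
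$$
Put $U=\delta(1-f)-w$ and
$$
y(t)=\int_{\Sigma_2}(U-t)_+\rho\,dx,\qquad m(t)=\int_{\Sigma_2\cap\{U>t\}}\rho\,dx .
$$
Letting $k\to\infty$, we get $y\leq C\delta m^{1+1/n}=C\delta(-y')^{1+1/n}$ for almost every $t>0$. Integration shows that $y(t)=0$ once $t\geq C\delta m(0)^{1/n}$. By \eqref{small} we can fix $\kappa$ so that this threshold is at most $\delta/4$. Then $w\geq\delta/4$ almost everywhere on $\Sigma_{1/2}$, which proves \eqref{osc}.

\smallskip
\emph{Step 5: conclusion.} Return to the original coordinates. Since $f$ is Lipschitz, its section of height $r$ at $x_0$ contains a ball of radius $cr$ about $x_0$. Iterating \eqref{osc} therefore shows that $V$ is locally H\"older continuous. By \cite{Ca2}, $f$ is locally $C^{2,\beta}$.

For $\zeta\in C_c^\infty(Q)$ we have $\int S_k\zeta\,d\xi=\int\nabla_x\rho_k\cdot(\nabla\zeta)(\nabla f_k)\,dx$. Since $\nabla_x\rho_k\to\nabla_x\rho$ weakly in $L^1_{loc}$, the function $V\in W^{1,2}_{loc}(Q)$ solves $\operatorname{div}(H\nabla V)=-A$. Schauder theory gives $V\in C^{1,\beta}$, hence $f,u\in C^{3,\beta}$, and higher regularity follows by bootstrapping.

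The measures $D^2f_k\,dx$ converge weakly to $D^2f\,dx$. So the nonnegative functions
$$
\tfrac1n\tr\big((D^2f)^{-1}D^2f_k\big)-(\rho_k/\rho)^{1/n}
$$
tend to zero in $L^1_{loc}(dx)$. Since $\rho_k/\rho\to1$, this forces $D^2f_k\to D^2f$ locally in measure. As $\rho_k\,dx$ is uniformly absolutely continuous, $H_k\to H$ in measure on $Q$. Lemma \ref{fisher} gives the remaining assertions.
\end{proof}

Next we show that no flux crosses $\partial Q\cap\Delta$.

\begin{prop}\label{flux}
For $g\in C^\infty(\R^n)$ we have $\int_Qu^{ij}g_{ij}=\cL_{Q,A}(g)$. For continuous convex $g$ on $\overline Q$, with $g_{ij}$ its Hessian measure,
\begin{equation}\label{loc}
\cL_{Q,A}(g)\geq\int_Qu^{ij}g_{ij}.
\end{equation}
Moreover $\cL_A\geq\cL_{Q,A}$ on $\cC$. If $u\in L^1(Q)$, then $\cL_{Q,A}(u)\leq n|Q|$.
\end{prop}

\begin{proof}
Define a distribution by $\nu(g)=\int_Q(u^{ij}g_{ij}+Ag)$, and let $\sigma_Q$ be the restriction of $\sigma$ to $\overline Q$. We must show that $\nu=\sigma_Q$.

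Let $\chi_R=\chi(x/R)$, where $\chi$ is a standard cutoff supported in $\{|x|\leq2\}$. Then $\chi_R$ has compact support in $Q$. Along each line parallel to the $\xi_i$ axis, $\int_{\{|u_i|\leq2R\}}u_{ii}\,d\xi_i\leq4R$. Hence
\begin{equation}\label{cap}
\E(\chi_R)\leq CR^{-2}\int_{\{|\nabla u|\leq2R\}}\tr D^2u\leq C/R .
\end{equation}
Also $H\nabla_\xi\chi_R=O(1/R)$, so we may integrate by parts once:
$$
\nu(g)=\int_Q(Ag-Z\cdot\nabla g).
$$
For any $T$ the function $p=(V+T)_+$ is bounded. Testing $\Box V=-A$ with $\chi_R^2p$ and using \eqref{cap} gives $\E(p)<\infty$. Let $g\geq0$, and test with $g\theta\chi_R$, where $\theta=\min(p,1)$. Since $\langle V,\theta\rangle\geq0$,
$$
\int_Q\theta\chi_R(Ag-Z\cdot\nabla g)\geq\int_Qg\theta\langle V,\chi_R\rangle\geq-C\,\E(p)^{1/2}\E(\chi_R)^{1/2}.
$$
Let $R\to\infty$ and then $T\to\infty$. This shows that $\nu$ is a nonnegative measure.

If $\bD\cap\operatorname{supp}g\subset\widehat Q$, we can pass to the limit in \eqref{ibp} and get $\nu(g)=\int g\,d\sigma$. The intersection of $\overline Q$ with a facet is convex, and its interior in the hyperplane of that facet lies in $\widehat Q$. So $\sigma(\overline Q\setminus\widehat Q)=0$, and $\nu\geq\sigma_Q$.

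It remains to compare total masses. The function $g=e^{-u_k/T}$ satisfies $u_k^{ij}g_{ij}\geq-ng/T$. Insert it in \eqref{ibp} and let $k\to\infty$. By \eqref{epi} and Fatou's lemma,
\begin{equation}\label{mass}
\cL_{Q,A}(e^{-u/T})\geq-n|Q|/T .
\end{equation}
Letting $T\to\infty$ gives $\nu(1)=\int_QA\leq\sigma_Q(1)$. Hence $\nu=\sigma_Q$.

By dilation and mollification, a continuous convex function on $\overline Q$ is a uniform limit of smooth convex ones, and \eqref{loc} follows. For smooth convex $g$ on $\bD$, \eqref{ibp} gives $\cL_{S_k}(g)\geq\int_Qu_k^{ij}g_{ij}$. So $\cL_A\geq\cL_{Q,A}$ on $\cC$. Finally, since $\cL_{Q,A}(1)=0$, \eqref{mass} reads $\cL_{Q,A}(T(1-e^{-u/T}))\leq n|Q|$. If $u\in L^1(Q)$ we may let $T\to\infty$.
\end{proof}

\section{Boundary regularity}\label{s5}

We keep the notation of Section \ref{s4}. Steps 2--4 below localize arguments of Chen--Cheng \cite{CC}. Their entropy bound is not available here, and Step 1 takes its place.

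\begin{prop}\label{bdry}
Suppose that the $S_k$ are uniformly bounded, uniformly Lipschitz, and convergent in $C^\infty_{loc}(\widehat Q)$. Then the metrics converge in $C^\infty_{loc}(M_Q)$ to a smooth K\"ahler metric.
\end{prop}

\begin{proof}
Let $p\in\widehat Q$. Choose integral affine coordinates in which $p=0$ and $\bD$ is given near $p$ by $\xi_1,\dots,\xi_m\geq0$, where $0\leq m\leq n$. Put $D_\delta=[0,\delta]^m\times[-\delta,\delta]^{n-m}$. Fix $\delta$ so that $D_{4\delta}$ lies in $\widehat Q$ and meets no other facet. Write
$$
|x|_+=\sum_{i\leq m}(x_i)_++\sum_{i>m}|x_i|,\qquad |x|_-=\sum_{i\leq m}(-x_i)_+ .
$$
We take $k$ large and drop the index $k$. Constants are independent of $k$ unless written $C_k$, and we enlarge $\Lambda$ so that $|S|\leq\Lambda$. By $f(0)=0$ and \eqref{epi}, for every $\eps>0$,
\begin{equation}\label{fb}
3\delta|x|_+-\eps|x|_--C_\eps\leq f\leq C|x|_+ .
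\end{equation}

With $x_i=\log|z_i|^2$, the function $f$ is a smooth potential for the metric $\omega_f$ on the chart $Y=\C^m\times(\C^*)^{n-m}$ of $M$. The function
$$
f_0=\delta\sum_{i\leq m}\log(1+e^{x_i})+\delta\sum_{i>m}\log(2+e^{x_i}+e^{-x_i})
$$
is a potential on $Y$ for a product metric $\omega_0$ on $(\mathbb P^1)^n$. We have $f_0=\delta|x|_++O(1)$ and $\log\det D^2f_0=-|x|_+-|x|_-+O(1)$. Put
$$
\phi=f-f_0,\quad F=\log(\omega_f^n/\omega_0^n),\quad \tau=\tr_{\omega_0}\omega_f,\quad\tau'=\tr_{\omega_f}\omega_0 .
$$
Then
\begin{equation}\label{FF}
\Box\phi=n-\tau',\qquad|\Box F|\leq\Lambda+C\tau' .
\end{equation}
Since $u$ is bounded on $D_{3\delta}$, we have $\phi\geq2\delta|x|_+-C_k$, so $\phi$ is proper on $Y$. The charts of $M$ and of $(\mathbb P^1)^n$ are related by monomial maps which are regular on $Y$. So $e^{|F|}$, $\tau$, $\tau'$ and the derivatives of $F,\phi,\tau$ are at most $C_ke^{C|x|_+}$. When the coefficients $b$ and $\lambda$ below are large, these bounds justify the maximum principles and the integrations by parts on $Y$.

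\smallskip
\emph{Step 1: a bound in measure.} We claim that for $T\geq1$,
\begin{equation}\label{trans}
\big|\{|x|_->C(|x|_++T)\}\big|\leq C/T .
\end{equation}
We may assume $m\geq1$. Let $p'=-\kappa(e_1+\dots+e_m)$, with $\kappa<\delta$ small. Let $l_\xi$ be the tangent affine function of $u$ at $\xi$. By \eqref{epi} we can choose $R=R(\kappa)$ so that $E=\{\xi\in\Delta:l_\xi(p')>R\}$ misses the compact set
$$
K=[\kappa,3\delta]^m\times[-3\delta,3\delta]^{n-m}\subset Q .
$$
Let $\tilde u\in\cC$ be the supremum of the affine functions $l\leq u$ with $l(p')\leq R$. Then $h=u-\tilde u\geq0$ vanishes on $\Delta\setminus E$.

For $\xi\in E$, let $y$ be the point at which the segment from $p'$ to $\xi$ enters $\bD$, and write $\xi=p'+s(y-p')$. The point $y$ lies on a facet through $p$, so $d\xi=\kappa s^{n-1}ds\,d\sigma(y)$. Comparing $l_\xi$ with the functions $l$ gives
\begin{equation}\label{ray}
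h(p'+t(\xi-p'))\geq t\,h(\xi)+(1-t)(l_\xi(p')-R),\qquad 1/s\leq t\leq1 .
\end{equation}
In particular the segment $(y,\xi]$ lies in $E$. If $y\in D_\delta$, then $2y-p'\in K$, so $s\leq2$. If $y\notin D_\delta$, then $|y-p'|\geq\delta$. In both cases $s\leq s_0$, with $s_0$ independent of $\kappa$.

By \eqref{ray} with $t=1/s$, we have $\int h\leq\kappa s_0^{n+1}\int_{\partial\Delta}h\,d\sigma$. Fix $\kappa$ with $\Lambda\kappa s_0^{n+1}\leq\frac12$. Then \eqref{Lu} gives
$$
\tfrac12\int_{\partial\Delta}h\,d\sigma\leq\cL_S(u)-\cL_S(\tilde u)\leq n|\Delta| .
$$
If $l_\xi(p')>R+T$, then \eqref{ray} gives $s-1\leq s_0h(y)/T$. So such points have measure at most $C/T$. Since $l_\xi(p')=p'\cdot x-f\geq\kappa|x|_--C|x|_+$, this proves \eqref{trans}.

By Proposition \ref{det}(a), $F\leq|x|_++|x|_-+C$. Put $G=F-b\phi$. From \eqref{trans} and \eqref{fb}, with $\eps$ small, we conclude that for every large $b$
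\begin{equation}\label{tight}
|\{G>T\}|\to0\ \text{ as }T\to\infty,\ \text{ uniformly in }k.
\end{equation}

\smallskip
\emph{Step 2: bounds for $F$ and $\phi$.} Let $0<\eps\leq1$. Given $\eta>0$, choose $T>0$ with $|\{G>T\}|\leq\eta$. Let $\theta(G)\in[0,1]$ be a smooth cutoff, equal to $0$ for $G\leq T$ and to $1$ for $G\geq T+1$. It has compact support in $Y$. By Yau's theorem \cite{Y} we can solve on $(\mathbb P^1)^n$
$$
(\omega_0+\sqrt{-1}\partial\bar\partial\psi)^n=c\,(1+\eta^{-1}\theta(G)e^F)\,\omega_0^n,\qquad\sup\psi=0 .
$$
Here $c\leq1$ is bounded below in terms of $\delta$ and $n$. By \eqref{FF},
$$
\Box(G+\eps\psi)\geq-\Lambda-bn+\eps n\big(c\,\theta(G)/\eta\big)^{1/n}.
$$
If $\eta$ is small, then $\theta(G)<1$ at the maximum of $G+\eps\psi$. So
\begin{equation}\label{Gpsi}
G\leq T+1-\eps\psi .
\end{equation}
The function $f_0+\psi$ is convex in $x$ with gradient in $D_\delta$, so $\psi\geq-C(1+|x|)$. After renaming $\eps$, we have $G\leq\eps|x|+C_\eps$ for every $\eps>0$.

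Repeat the argument with $b+1$ in place of $b$, and with coefficient $1$ in front of $\psi$. On the support of the new cutoff we have $\phi<G$, hence $F=G+b\phi\leq(b+1)(\eps|x|+C_\eps)$. For small $\eps$ the new density is therefore bounded in $L^2(\omega_0^n)$. So the new $\psi$ is bounded, by Ko\l odziej's theorem \cite{Ko}, and \eqref{Gpsi} gives $F\leq(b+1)\phi+C$. At the minimum of $\phi$ we have $F\geq0$. Hence $\phi\geq-C$.

Now replace $f_0$ by $f_0/2$, keeping the notation. Then
$$
\tfrac\delta2|x|_+-C\leq\phi\leq C(1+|x|_+).
$$
For large $b$, \eqref{FF} gives $\tau'\leq C$, hence $F\geq-C$, at the minimum of $F+b\phi$. Altogether $|F|\leq C(1+|x|_+)$.

\smallskip
\emph{Step 3: integral bounds for the metric.} For $q\geq2$ and $\lambda$ large put
$$
P=qF+(q+1)\lambda\phi\geq-C,\qquad U=\tau e^{-P-F}.
$$
Let $\Box_0$ be the Laplacian of $\omega_0$. The Aubin--Yau inequality $\Box\log\tau\geq\tau^{-1}\Box_0F-C\tau'$ and \eqref{FF} give
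$$
\Box\log U\geq(q\tau)^{-1}\Box_0P+\tau'-C_q .
$$
Integrate against $U^q\omega_f^n$. The left side gives $-qI$, where $I=\int_YU^q|\nabla\log U|_f^2\,\omega_f^n$. The first term on the right gives
\begin{align*}
\frac1q\int_YU^{q-1}e^{-P}\Box_0P\,\omega_0^n&\geq-\frac{(q-1)^2}{4q}\int_YU^{q-1}e^{-P}|\nabla\log U|_0^2\,\omega_0^n\\
&\geq-\frac q4I .
\end{align*}
Here we integrated by parts, completed the square, and used $|\cdot|_0^2\leq\tau|\cdot|_f^2$ for gradients. Therefore $\int_YU^q(\tau'-C_q)\,\omega_f^n\leq0$. On the set $\{\tau'\leq C_q+1\}$ we have $\tau\leq ne^F(\tau')^{n-1}\leq Ce^F$, so $U\leq C$ there. It follows that $\int_YU^q\omega_f^n\leq C$. Thus $\tau$ and $\tau'$ are bounded in $L^q_{loc}(Y)$ for every $q$.

\smallskip
\emph{Step 4: conclusion.} Work in a coordinate ball of $Y$, and redefine $F$ and $\tau$ using the flat metric. Then $F$ is bounded, $\Box F=-S$ and $R_{i\bar j}=-F_{i\bar j}$. With norms and covariant derivatives taken with respect to $\omega_f$, Bochner's formula gives
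$$
e^{-F/2}\,\Box\big(e^{F/2}|\nabla F|^2\big)=|F_{;ij}+\tfrac12F_iF_j|^2+|F_{i\bar j}|^2-2\operatorname{Re}(S_iF_{\bar i})-\tfrac12S|\nabla F|^2 .
$$
Also $\Box\tau\geq-\tau|F_{i\bar j}|$, and $|\nabla S|^2\leq C\tau$ because $S$ is Lipschitz in $\xi$. Hence $\Theta=e^{F/2}|\nabla F|^2+\tau$ satisfies $\Box\Theta\geq-C\tau\Theta$. Caccioppoli's inequality for $F$ bounds $\Theta$ in $L^1_{loc}$. By Step 3, Moser iteration for non-uniformly elliptic operators \cite{Tr} bounds $\Theta$ locally.

So the metrics are locally uniformly equivalent and $F$ is locally Lipschitz. The $C^{2,\beta}$ estimate of \cite{W} and Schauder theory then bound the potentials in $C^{4,\beta}_{loc}(Y)$. The image of $Y$ under the limiting moment map is relatively open in $\{\xi_1,\dots,\xi_m\geq0\}$ and lies in $\overline Q$, so it lies in $\widehat Q$. Thus all derivatives of $S$ are controlled, and the convergence is in $C^\infty_{loc}(Y)$. The image contains $p$, because the limiting potential is proper and so has a minimum. Passing to symplectic coordinates gives smooth convergence near $\mu^{-1}(p)$.
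\end{proof}

\section{Proof of Main Theorems}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{lem_good}, $\s(u_k)\to B$ in $L^2$, so Section \ref{s4} applies with $A=B$. Proposition \ref{decomp} gives the sets $Q_\alpha$ and (3). On a piece $Q$, Proposition \ref{flux} gives
$$
0=\cL_B(\Phi)\geq\cL_{Q,B}(\Phi)\geq\int_Qu^{ij}\Phi_{ij}.
$$
So $B=-\Phi$ is affine on $Q$. Now (1) is Proposition \ref{reg}, and (2) follows from Proposition \ref{flux}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(1) Let $Q$ be a piece, and let $D$ be a ball whose triple $3D$ is relatively compact in $Q$. Every convex $g$ satisfies $\inf_l\sup_D|g-l|\leq C\int_{3D}\sum g_{ii}$. By Proposition \ref{flux}, the right side is at most $C\cL_B(g)$ for $g\in\cC$. So $Q\subset\Delta^s$. Applying this to every subsequence gives the collapsing over $\Delta\setminus\Delta^s$.

Suppose that $\cL_B(u_k)$ is bounded, and let $D$ be a ball as in the definition of $\Delta^s$. Then $u_k$ is bounded on $D$ modulo affine functions. So $\det D^2u_k$ is bounded in $L^1_{loc}(D)$, and $\det H_k$ cannot tend to zero in measure on $D$. Thus $D$ meets a piece $Q$, and \eqref{epi} forces $D\subset Q$. Hence $\Delta^s=\bigcup Q_\alpha$. Such a sequence exists by Lemma \ref{lem_good}, so the components of $\Delta^s$ are convex.

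(2) Take the sequence of Lemma \ref{lem_good} and pass to the subsequence of Theorem \ref{thm1}. Since $B$ is affine on each $\widehat Q$, Proposition \ref{bdry} applies. The volume and the $L^2$ norm of the curvature are bounded along the sequence, so they are finite in the limit. The compactly supported functions $\chi_R$ tend to $1$ almost everywhere, and their energy tends to zero by \eqref{cap}. This is parabolicity.

(3) After rescaling time and adding a function of $t$, the flow is $\partial_tu=-S$, where $S=\s(u)$. The function $d(t)=\|S\|_2^2-\|B\|_2^2\geq0$ is nonincreasing. By \eqref{Lu} and \eqref{pyth},
\begin{equation}\label{dist}
\frac12\frac d{dt}\|u-t\Phi\|_2^2=-\int(S-B)(u-t\Phi)=n|\Delta|-\cL_B(u)-t\cL_S(\Phi).
\end{equation}
The right side is at most $n|\Delta|$, so $\|u(t)-t\Phi\|_2\leq C\sqrt t$ for $t\geq1$.

Put $\F(u)=\cL_B(u)-\int\log\det D^2u$. By \eqref{ibp} and \eqref{pyth},
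$$
\frac d{dt}\F(u)=-\int(S-B)S\leq-\frac12d(t).
$$
Convexity of $-\log\det$, together with \eqref{ibp} and $\cL_B\geq0$, gives
\begin{align*}
\F(u(t))&\leq\F(\tfrac12u(2t))+\|S(t)-B\|_2\,\|u(t)-\tfrac12u(2t)\|_2\\
&\leq\F(u(2t))+n|\Delta|\log2+C\sqrt{t\,d(t)} .
\end{align*}
On the other hand $\F(u(t))-\F(u(2t))\geq\frac12t\,d(2t)$. Thus $y(t)=t\,d(t)$ satisfies $y(2t)\leq C(1+\sqrt{y(t)})$ for $t\geq1$, and so $y$ is bounded. In particular $d(t)\to0$, as was first shown in \cite{Sz1}. The second equality in \eqref{dist} now gives
$$
\cL_B(u)\leq n|\Delta|+\|S-B\|_2\|u-t\Phi\|_2\leq C .
$$

(4) Let $u$ and $\hat u$ be limit potentials on $Q$ of two such sequences. Since $\cL_{Q,B}(u_k)\leq\cL_B(u_k)\leq C$, uniform stability and Fatou's lemma give $u,\hat u\in L^1(Q)$. Apply \eqref{loc}, for the metric $\hat u$, to the dilations of $u$ about a point of $Q$, and let the dilation factor tend to $1$. With the last assertion of Proposition \ref{flux}, this gives
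$$
\int_Q\hat u^{ij}u_{ij}\leq\cL_{Q,B}(u)\leq n|Q| .
$$
By symmetry, $\int_Q(\hat u^{ij}u_{ij}+u^{ij}\hat u_{ij}-2n)\leq0$. The integrand is nonnegative and vanishes only where the two Hessians agree. Hence $u-\hat u$ is affine. Since every subsequence has a further subsequence converging on $Q$, the whole sequence converges there.
\end{proof}

\end{document}
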